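\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HB}{\overline{\mathbb{H}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\htop}{h_{\mathit{top}}}
\newcommand{\hniel}{h_{\mathit{niel}}}
\newcommand{\inr}{\operatorname{int}}
\begin{document}

\title{Entropy-minimising surface homeomorphisms relative to totally disconnected invariant sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the least topological entropy in the isotopy class of an orientation-preserving surface diffeomorphism relative to an arbitrary infinite, closed, totally disconnected invariant set $X$. Examples are the closure of finitely many homoclinic orbits, and any invariant Cantor set.
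The least entropy is attained by a homeomorphism. It is the larger of the entropy on $X$ and a \emph{Nielsen entropy}, which is read off from the action of the class on the circle at infinity.
The result holds for every class in which intersection numbers of curves grow at most exponentially.
The minimiser is a \emph{taut representative}, which permutes a family of curves containing every isotopy class, any two of them in minimal position. We show that every class has such a representative.
\end{abstract}

{\setlength{\parskip}{0pt}\tableofcontents}

\section{Introduction}

Smale \cite{Smale} showed that one transverse homoclinic orbit is enough to make a diffeomorphism chaotic. On a surface, the way in which an invariant set $X$ is embedded gives quantitative information of this kind. One would like to know exactly how much entropy is shared by all maps isotopic to a given one relative to $X$, and whether some map has no more than this.

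For finite $X$ both questions are answered by Nielsen-Thurston theory \cite{Thurston,FLP}. Each class has a representative of least entropy, and the orbits of a pseudo-Anosov representative are shadowed in every isotopic map \cite{Handel85}.

The first infinite sets to be studied were finite unions of homoclinic and heteroclinic orbits; see Handel \cite{Handel99}. Collins \cite{Collins02,Collins03} described such orbits by a \emph{trellis}, made of compact pieces of stable and unstable manifolds. His main theorem says that the infimum of the entropies of the diffeomorphisms with a given well-formed trellis is the entropy of a finite graph map. He also showed that this infimum need not be attained by any of these diffeomorphisms.

Later work has concentrated on endperiodic maps, which are described by Handel-Miller theory \cite{CCF}. Mendoza \cite{Mendoza} applied this theory to homoclinic orbits. Landry, Minsky and Taylor \cite{LMT} showed that an atoroidal endperiodic class has a representative which minimises the growth rate of periodic points among endperiodic maps, and Buckminster \cite{Buckminster} strengthened the count of periodic points. All these results rely on the map being very simple outside a compact subsurface.

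Much less is known for general $X$. Boyland and Hall \cite{BoylandHall} gave sufficient conditions for periodic orbits to persist under isotopy relative to a compact set. Bestvina, Fanoni and Tao \cite{BFT} classified a family of mapping classes of infinite-type surfaces without pseudo-Anosov behaviour. For the plane minus a Cantor set, Bavard, Calegari and Walker \cite{BCW} recently pointed to the lack of any theorem identifying the least entropy in a mapping class.

The purpose of this paper is to supply such a theorem. Let $f$ be an orientation-preserving diffeomorphism of a closed surface, and $X$ any infinite, closed, totally disconnected invariant set. We prove that
\[
 \min\{\htop(g): g \textrm{ a homeomorphism isotopic to } f \textrm{ relative to } X\}
 =\max\{\htop(f|_X),\,\hniel[f;X]\},
\]
where $\hniel[f;X]$ is defined by the action on the circle at infinity. In comparison with \cite{Collins02}, there is no assumption of finiteness, hyperbolicity or irreducibility, $X$ may carry any recurrent dynamics, and the infimum is always a minimum. Smoothness of $f$ can be replaced by the assumption that intersection numbers grow at most exponentially.

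Our isotopies fix $X$ rather than a trellis, and our minimiser is only a homeomorphism. We make no claim about approximation by diffeomorphisms, and we do not know whether the growth assumption can be dropped.

In Section~\ref{sec:classes} we define the Nielsen entropy and state the main theorem. In Section~\ref{sec:forcing} we show that it is a lower bound for the entropy. As in Handel's shadowing theorem \cite{Handel85}, the point is that expansion overcomes a bounded error. Here the error is bounded only along lifts of closed curves, so we work with half-planes instead of distances.

In Section~\ref{sec:taut} we construct taut representatives. They play the role of the minimal extensions of \cite{Collins02}, but for all curves and all iterates at once. We close up a compact piece of the map and apply Thurston's theorem; a different way of borrowing structure from a compact surface is used in \cite{LMT}. We then pass to a limit by collapsing continua. Monotone quotients are also used in \cite{dCP,GST}, where they give factors of the original map. Our representative is not obtained as a factor.

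In Section~\ref{sec:entropy} we show that a taut representative has no more entropy than is forced. The scheme is that of Katok's horseshoe theorem \cite{Katok}. Convexity of cylinder sets takes the place of smoothness, as it does in Buzzi's work on piecewise affine maps \cite{Buzzi}. Some standard facts about curves are proved in Appendix~\ref{sec:appendix}.

\section{Isotopy Classes and Ideal Horseshoes}
\label{sec:classes}

In this section we introduce the objects of study and state the main theorem.

\subsection{Relative mapping classes}

Throughout, $M$ is a closed connected oriented surface, $f$ is an orientation-preserving homeomorphism of $M$, and $X=f(X)$ is an infinite, closed, totally disconnected set. The complement $S=M\setminus X$ is a connected surface of infinite type whose ends are the points of $X$. Hence homeomorphisms and isotopies of $S$ extend to $M$.

\begin{definition}[Relative mapping class]
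The class $[f;X]$ consists of the homeomorphisms which are isotopic to $f$ through homeomorphisms agreeing with $f$ on $X$.
\end{definition}

A \emph{curve} is a simple closed curve in $S$ which does not bound a disc containing fewer than two points of $X$. We write $i(\alpha,\beta)$ for the geometric intersection number in $S$.

\begin{definition}[Exponential type]
The class $[f;X]$ has \emph{exponential type} if, for every pair of curves $\alpha,\beta$,
\[ \rho(\alpha,\beta)=\limsup_{n\to\infty}\frac1n\log\bigl(1+i(f^n\alpha,\beta)\bigr)<\infty . \]
\end{definition}

Every class containing a Lipschitz homeomorphism, and in particular a $C^1$ diffeomorphism, has exponential type. Indeed, if $\alpha$ is smooth then the length of $f^n\alpha$ grows at most exponentially, and $f^n\alpha$ crosses a fixed annular neighbourhood of $\beta$ at least $i(f^n\alpha,\beta)$ times.

\subsection{Ideal horseshoes}

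Give $S$ a complete hyperbolic metric by gluing pairs of pants whose boundary components are cusps or have length $1$. The universal cover is the hyperbolic plane $\HH$, and the limit set of the deck group is the whole circle $\partial\HH$. Every lift $w$ of a homeomorphism of $S$ extends to a homeomorphism of the closed disc $\HB$, and its boundary values do not change during an isotopy \cite{CC}. If $A$ is a geodesic, a half-plane or a strip between two geodesics, then $w_*A$ denotes the set of the same kind obtained by applying $w$ to the ideal boundary of $A$. Half-planes and strips are taken to be closed subsets of $\HB$, and interiors are relative to $\HB$.

\begin{definition}[Frame]
A \emph{frame} consists of half-planes $H_1,H_2,H_3,H_4$ with $H_1\cap H_3=H_2\cap H_4=\varnothing$, such that the geodesics bounding $H_1$ and $H_3$ cross those bounding $H_2$ and $H_4$. We write $V$ for the strip between $H_1$ and $H_3$, and $U$ for the strip between $H_2$ and $H_4$.
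\end{definition}

Thus $U\cap V$ is a compact quadrilateral in $\HH$, and the arcs $I_j=H_j\cap\partial\HH$ cover the circle.

\begin{definition}[Ideal horseshoe and Nielsen entropy]
An \emph{ideal horseshoe} of period $n\geq1$ with $m$ branches is a frame together with lifts $w_1,\ldots,w_m$ of $f^n$ such that
\begin{enumerate}
\item $w_{i*}H_j\subset\inr H_j$ for $j=1,3$, and $w_{i*}^{-1}H_j\subset\inr H_j$ for $j=2,4$;
\item the strips $w_{i*}^{-1}V$ are pairwise disjoint, and so are the strips $w_{i*}U$.
\end{enumerate}
The \emph{Nielsen entropy} $\hniel[f;X]$ is the supremum of $(\log m)/n$ over all ideal horseshoes, and is $0$ if there are none.
\end{definition}

The definition uses only boundary values, so it depends only on the class. The name is explained by Theorem~\ref{thm:forcing}. The words of length $k$ in the $w_i$ are distinct, and form an ideal horseshoe of period $nk$ with $m^k$ branches.

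\begin{theorem}[Existence of entropy minimisers]
\label{thm:main}
\leavevmode
\begin{enumerate}
\item Every $g\in[f;X]$ satisfies $\htop(g)\geq\max\{\htop(f|_X),\hniel[f;X]\}$.
\item If $[f;X]$ has exponential type, there exists $g\in[f;X]$ for which equality holds.
\item In all cases there exists $g\in[f;X]$ with $\htop(g)\leq\sup_{\alpha,\beta}\rho(\alpha,\beta)$.
\end{enumerate}
\end{theorem}

\subsection{Taut families of curves}

The next definitions and lemmas apply both to $S$ and to closed hyperbolic surfaces. Different members of a family of curves are allowed to be isotopic.

\begin{definition}[Taut family]
The lifts of the curves of a family to the universal cover are called \emph{lines}. A finite family is \emph{taut} if its curves meet only in finitely many topologically transverse double points, and any two lines meet at most once.
\end{definition}

By the bigon criterion \cite{FM}, the last condition says that any two curves are in minimal position. It implies that a line meets any intersection of sides of other lines in an interval, possibly empty.

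\begin{lemma}
\label{lem:convex}
For a taut family, two points lying on no line can be joined by a path which crosses only the lines separating them, and crosses each of these once.
\end{lemma}

In particular, a component of the complement of the lines is determined by the sides on which it lies.

\begin{definition}[Rectangle]
Suppose that lines $\ell_1,\ell_2,\ell_3,\ell_4$, each with a chosen side, cross cyclically in four points, and that each of these points lies on the chosen sides of the other two lines. The intersection of the four closed sides is then a compact disc with these four corners, called a \emph{rectangle}.
\end{definition}

\begin{definition}[Order type]
Let $(c_a)$ and $(c_a')$ be taut families of oriented curves, with $c_a$ homotopic to $c'_a$. Lifting the homotopies matches their lines. The families have the same \emph{order type} if the matching preserves the relative position of any two lines with the same endpoints, and the order in which each of three pairwise crossing lines meets the other two.
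\end{definition}

\begin{lemma}
\label{lem:order}
\leavevmode
\begin{enumerate}
\item Taut families in given homotopy classes have finitely many order types.
\item Taut families with the same order type are ambient isotopic.
\item If each curve of a taut family is homotopic to a non-peripheral curve of a compact incompressible subsurface $F$, then the family is ambient isotopic to one in $F$.
\end{enumerate}
\end{lemma}

A \emph{core} of $S$ is obtained from $M$ by removing the interiors of at least four disjoint closed discs, such that each interior meets $X$ and together they cover $X$. Every compact subset of $S$ lies in a core \cite[Chapter 13]{Moise}.

The \emph{faces} of a finite family in $S$ are the components of its complement in $M$. The family is \emph{filling} if it has at least two members, its union is connected, and its faces are open discs. A taut family whose classes fill a core is filling, by Lemma~\ref{lem:order}(3). Any finite set of classes can be enlarged to fill a core.

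\section{Forced Dynamics}
\label{sec:forcing}

In this section we show that an ideal horseshoe forces dynamics in a compact part of $S$. The result applies to every member of the class, since $f$ is arbitrary.

\begin{theorem}[Dynamics forced by an ideal horseshoe]
\label{thm:forcing}
Suppose $[f;X]$ has an ideal horseshoe of period $n$ with $m>4$ branches. Then $f$ has a compact invariant subset of $S$ with entropy at least $\frac1n\log(m-4)$. Further, there is a constant $\kappa$ such that $f^{nt}|_S$ has at least $(m-4)^t/\kappa$ nonempty Nielsen classes of fixed points for every $t\geq1$.
\end{theorem}

\begin{proof}
The conditions on the frame are open, and axes of deck transformations are dense among geodesics. We may therefore assume that the four geodesics of the frame project to closed geodesics. Then there is a constant $d$ such that $w(\ell)$ lies within distance $d$ of $w_*\ell$, for every lift $w$ of $f^{\pm n}$ and every deck translate $\ell$ of one of the four. If $D$ is a half-plane bounded by $\ell$, it follows that $w(D)$ lies in the closed $d$-neighbourhood of $w_*D$. Let $\delta>0$ be the smaller of the widths of $U$ and $V$, and fix $k$ with $m^k\delta>d$.

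The strips $w_{i*}^{-1}V$ separate $H_1$ from $H_3$, so they are linearly ordered. So are the strips $w_{i*}U$. Call $i$ \emph{inner} if it is neither first nor last in either order. There are at least $m-4$ inner letters. Let $(\omega_t)_{t\in\Z}$ be a sequence of inner letters. For $s\leq t$ put $v_{s,t}=w_{\omega_{t-1}}\cdots w_{\omega_s}$ and $v_{t,s}=v_{s,t}^{-1}$, and let
\[ E_t^r=(v_{t-r,t})_*H_1 . \]
These half-planes decrease as $r$ increases, and $w_{\omega_t*}E_t^r=E_{t+1}^{r+1}$.

If $v$ is any lift of $f^{nr}$, then $v_*V$ contains $m^r$ disjoint deck translates of $V$, each separating its two sides. They are the strips $(vv'^{-1})V$, where $v'$ runs over the words of length $r$. If $i$ is inner, then for some $j$ the translate $(w_iw_j^{-1})V$ separates $w_{i*}H_1$ from $V$. Together these facts show that
\begin{equation}
\label{eq:chain}
 m^r \textrm{ disjoint translates of } V \textrm{ separate } E_t^{r+1} \textrm{ from the complement of } E_t^r .
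\end{equation}
Take $r=k$, and let $D_t$ be the smallest half-plane containing $E_t^{k+1}$ and all these translates. It is bounded by a translate of a side of $V$, it lies in $E_t^k$, and it contains the closed $d$-neighbourhood of $E_t^{k+1}$. Since $w_{\omega_t*}D_t\subset E_{t+1}^{k+1}$, we obtain $w_{\omega_t}(D_t)\subset D_{t+1}$. Hence
\[ A_1=\bigcup_{t\in\Z}v_{0,t}^{-1}(\inr D_t) \]
is an increasing union of open sets.

There is an open neighbourhood $O_1$ of $I_1$ in $\HB$ such that $vw_i(O_1)\subset\inr v_*H_1$ for all $i$ and all words $v$ of length $k+1$. It does not depend on $\omega$. If $v_{0,t}(x)\in O_1$ for some $t$, then $v_{0,t+k+2}(x)\in\inr D_{t+k+2}$, so $x\in A_1$.

Define $A_3$ and $O_3$ in the same way, and define $A_2,A_4,O_2,O_4$ by reversing time. Then $A_1\cap A_3=\varnothing$, since the unions are increasing and $H_1\cap H_3=\varnothing$. Similarly $A_2\cap A_4=\varnothing$. Regard $\HB$ as a square whose sides lie in the arcs $I_j\subset A_j$. Two closed sets, each separating one pair of opposite sides of a square, must intersect \cite[Chapter IV]{HW}. So some point $x$ lies in none of the $A_j$. All the points $x_t=v_{0,t}(x)$ then lie in the compact subset $B=\HB\setminus\bigcup O_j$ of $\HH$.

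The points of $S$ whose $f^n$-orbits stay in the projection of $B$ form a compact $f^n$-invariant set $\Lambda$. Suppose the orbits found for $\omega$ and $\omega'$ have $\epsilon$-close projections at times $0,\ldots,t$. Choose deck transformations $\gamma_s$ moving $x'_s$ to within $\epsilon$ of $x_s$. These lie in a fixed finite set. If $\epsilon$ is small, uniform continuity gives $w_{\omega_s}\gamma_s=\gamma_{s+1}w_{\omega'_s}$, so $v_{0,t}\gamma_0=\gamma_tv'_{0,t}$. Thus a given word $v_{0,t}$ is related in this way to boundedly many words $v'_{0,t}$. Hence $\htop(f^n|_\Lambda)\geq\log(m-4)$, and $\bigcup_{j<n}f^j\Lambda$ is the required set.

Finally, let $v$ be a word of length $t$ in the inner letters. Taking $\omega$ periodic shows that $v$ has a bounded orbit. By Brouwer's theorem on orientation-preserving homeomorphisms of the plane \cite{Franks}, it has a fixed point in $\HH$. By (\ref{eq:chain}), $v$ has exactly one fixed point in each $I_j$, attracting for odd $j$ and repelling for even $j$. The geodesic joining the attracting points lies in $U$, and the one joining the repelling points lies in $V$. They cross at a point $z(v)\in U\cap V$. A deck transformation conjugating $v$ to $v'$ takes $z(v)$ to $z(v')$, so it lies in a fixed finite set. Fixed points of non-conjugate lifts lie in different Nielsen classes, which proves the last statement.
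\end{proof}

\begin{example}
Let $f$ be Smale's horseshoe map of the sphere and $X$ its invariant Cantor set. No compact invariant subset of $S$ has positive entropy, so $\hniel[f;X]=0$, whereas $\htop(f|_X)=\log2$. The term $\htop(f|_X)$ in Theorem~\ref{thm:main} is therefore needed.
\end{example}

\section{Taut Representatives}
\label{sec:taut}

In this section we construct the representative which will minimise entropy. No growth assumption is needed. Let $\A=\N\times\Z$, let $\sigma(j,n)=(j,n+1)$, and let $J_N=\{1,\ldots,N\}\times\{-N,\ldots,N\}$.

\begin{theorem}[Existence of taut representatives]
\label{thm:taut}
There exist $g\in[f;X]$, curves $(c_a)_{a\in\A}$, and a closed set $Z\supset X$ disjoint from the curves, such that
\begin{enumerate}
\item every isotopy class of curves is represented, and $g(c_a)=c_{\sigma a}$ for all $a$;
\item every finite subfamily is taut;
\item $Z$ has full measure for every $g$-invariant probability measure, and any two points of $Z$ lie in different faces of some finite subfamily.
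\end{enumerate}
\end{theorem}

We call $g$ a \emph{taut representative}. Hyperbolic geodesics cannot be used for the $c_a$, since a mapping class need not preserve the order in which three geodesics cross. Our first task is to find an order type which is preserved.

\subsection{Straight paths in closed surfaces}

\begin{lemma}
\label{lem:straight}
Let $\Sigma$ be a closed oriented surface of genus at least two. Every orientation-preserving mapping class of $\Sigma$ has a representative $\psi$, with a finite invariant set of \emph{vertices}, and a closed path $\alpha^*$ in each class $\alpha$ of unoriented curves, such that
\begin{enumerate}
\item $\psi(\alpha^*)=(\psi\alpha)^*$;
\item the union of finitely many of the paths is a finite embedded graph, and each lift of a path is an embedded line;
\item two distinct lifts meet in the empty set, a point, or a compact arc whose ends are vertices.
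\end{enumerate}
\end{lemma}

\begin{proof}
By Thurston's classification \cite{Thurston,FM}, the class preserves a multicurve $\Delta$, possibly empty, such that the first return to each component of $\Sigma\setminus\Delta$ is periodic or pseudo-Anosov. Regard these components as punctured surfaces. They carry flat cone metrics, with angles at least $2\pi$ away from the punctures, for which the class has an affine representative $\psi$. In the pseudo-Anosov case use the invariant foliations. In the periodic case realise the first return conformally, take a nonzero cubic differential with at most double poles at the punctures, and use the metric of the product of its pullbacks.

We rebuild $\Sigma$ from these pieces. Replace each puncture by its circle of directions. On these circles choose a finite invariant set of directions, at least one on each circle, none of which is the direction of a segment joining cone points or punctures. In the pseudo-Anosov case the unstable directions will do, and in the periodic case generic orbits will do. They cut the circles into \emph{sectors}.

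Attach a collar to each circle, made of one triangle based on each sector and one triangle between each two consecutive ones. The \emph{apex} of a sector is the opposite corner of its triangle, and lies on the far boundary of the collar. For each component of $\Delta$, join the two collars by a flat annulus $(\R/\Z)\times[0,1]$, with the apexes equally spaced on each boundary circle. Extend $\psi$ over the triangles by coning and over the annuli by affine maps. Changing these affine maps by integer shears changes $\psi$ by Dehn twists about $\Delta$, so we can arrange that $\psi$ is in the given class. The vertices are the interior cone points and the apexes.

In the universal cover, collapse each lift of an annulus, with its two collars, to a point, called a \emph{node}. The result $K$ is a simply connected Euclidean complex with finitely many shapes of cells which satisfies the link condition. It is therefore $\mathrm{CAT}(0)$, and a deck transformation without a fixed point has an axis \cite[II.5, II.6]{BH}. The axes of such a transformation form a single line or a flat strip of finite width, and in the second case we choose the middle line. Affine maps preserve middle lines and the condition that an angle be at least $\pi$. Hence lifts of $\psi$ permute the chosen axes.

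If $\alpha$ is in $\Delta$, let $\alpha^*$ be the middle circle of its annulus. Otherwise, turn the chosen axis into a path in the universal cover as follows. Where it passes through a node, it arrives and leaves in directions belonging to lifted sectors. Join each of these two directions to its apex by a straight segment in the triangle. Then join the two apexes by a straight segment in $\R\times[0,1]$. This last segment may cross the strip, run along its boundary, or be a point. The projection of the path is $\alpha^*$.

Statements (1) and (2) hold by construction. Two distinct axes meet in a convex set, which is bounded because distinct lifts of closed curves which are not parallel have no common endpoint. At a common node, the two segments in the strip meet in a connected set, and two segments in the collars either coincide or meet at most at an apex. So the two paths also meet in a connected set. They can stop running together only at a vertex. Finally, an axis passes through a node at most once, so its path meets the middle line of the strip at most once. This proves (3).
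\end{proof}

\subsection{Chords}

Many paths may pass through one point, and we need an invariant way of separating them. A \emph{chord} in a cyclically ordered set is a pair of distinct points $\{u,v\}$. Its \emph{sides} are the oriented intervals $A=[u,v]$ and $A^*=[v,u]$. We write $[u,v]<[u',v']$ if $u',u,v,v'$ are distinct and occur in this cyclic order. This is a partial order, and it is reversed by $*$.

\begin{lemma}
\label{lem:chords}
Let a cyclic group act on a cyclically ordered set, preserving the order and a countable set of chords with no common ends. Suppose no element exchanges the ends of a chord. Then any finite set of the chords can be drawn in a disc without triple points, so that linked chords cross once and unlinked chords are disjoint. This can be done so that the order in which one chord meets two others is independent of the finite set and invariant under the group.
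\end{lemma}

\begin{proof}
We first choose a \emph{short} side of each chord, invariantly, so that any side below a short side is short. The method is the usual one for $2$-satisfiability \cite{APT}. Write $A\preceq B$ if $hA\leq B$ for some group element $h$. We cannot have both $A\preceq A^*$ and $A^*\preceq A$. For if $hA\leq A^*$ and $kA^*\leq A$, then
\[ khA^*=hkA^*\leq hA\leq A^*\leq kA . \]
This gives $hA^*\leq A$, so $A^*\leq hA$. Then $hA=A^*$, contrary to hypothesis.

Go through the chords in turn. If neither side of a chord is yet short, choose a side $A$ with $A^*\not\preceq A$, and declare every $B\preceq A$ short. No conflict arises. If $B\preceq A$ and $B^*\preceq A$, then $A^*\preceq B\preceq A$. If $B\preceq A$ and $B^*$ was already short, then so was $A^*\preceq B^*$.

Place the ends of finitely many chords on $\R/\Z$ in their cyclic order. Model the disc as the set of arcs $[x,y]$ of $\R/\Z$, where arcs of length $0$ form the boundary and arcs of length $1$ are identified to the centre. Draw the chord with short side $A=[u,v]$ as the path
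\[ \{[u,y]:y\in A\}\cup\{[x,v]:x\in A\}. \]
Two short sides never cover the circle, so they are disjoint, nested, or overlap in a single arc. In the first two cases the paths are disjoint. In the third they cross exactly once, at the point given by that arc. Going from $u$ to $v$, we meet first the chords whose short sides contain $u$, and then those whose short sides contain $v$. Each group is met in the order of its ends in $A$. This rule has the required properties.
\end{proof}

\subsection{Invariant order types}

\begin{proposition}
\label{prop:closed}
Let $\psi$ be an orientation-preserving homeomorphism of a closed surface $\Sigma$ of genus at least two, and $\alpha_1,\ldots,\alpha_N$ oriented curves. There is a taut family $(c_a)_{a\in J_N}$, with $c_{(j,n)}$ homotopic to $\psi^n\alpha_j$, such that $(\psi c_a)_{a\in J}$ and $(c_{\sigma a})_{a\in J}$ have the same order type whenever $J\cup\sigma J\subset J_N$.
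\end{proposition}

\begin{proof}
We may take $\psi$ as in Lemma~\ref{lem:straight}. A \emph{strand} is an index $(j,n)$, with $j\leq N$ and $n\in\Z$, together with a lift of $(\psi^n\alpha_j)^*$. It is oriented as $\psi^n\alpha_j$ is. An \emph{edge} is an arc of a lifted path between consecutive vertices. Let $\mathcal G$ be the group of pairs $(n,w)$, where $w$ is a lift of $\psi^n$. It permutes the strands, changing indices by $\sigma^n$. The stabiliser of a point or an edge contains no nontrivial deck transformation, so it is cyclic. If the generator of the stabiliser of an edge reverses it, subdivide the edge at the fixed point. We can now orient all edges $\mathcal G$-invariantly.

We order the strands running along an edge $e$ from right to left. First consider strands with the same path; this rule also covers paths without vertices. If two of them have the same orientation, the one with lexicographically larger index lies to the left of the other. If they have opposite orientations, each lies to the right of the other.

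If the paths are different, they share a compact arc containing $e$. At each end of the arc one path leaves to the left of the other. We use the order given by the end which is fewer edges away from $e$, and the forward end in case of a tie. This puts crossings in the middle of common arcs, a familiar device; compare \cite{NC}. The rule compares lexicographically the edges one step ahead of $e$, one step behind, two steps ahead, and so on. It is therefore a total order, and it is $\mathcal G$-invariant.

Each strand through a point $y$ has two germs at $y$. The cyclic order of paths around $y$, refined by the orders just defined, cyclically orders all these germs. Thus the strands through $y$ give chords with no common ends. An element of $\mathcal G$ fixing a strand is a deck transformation, so no element exchanges the ends of a chord. Apply Lemma~\ref{lem:chords} to the stabiliser of one point in each $\mathcal G$-orbit, and transport the result by $\mathcal G$.

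The paths with indices in $J_N$ form a finite graph, which we subdivide at the ends of all their edges. Thicken it to a union of discs and ribbons. Draw the strands disjointly in each ribbon in the given order, and in each disc as in Lemma~\ref{lem:chords}. Strands with the same path do not cross. Along a common arc of different paths, the relative position of two strands changes at most once, so they cross at most once. The same holds if the paths meet in a single point. Two strands with the same index have unlinked endpoints, so they are disjoint. We have therefore drawn a taut family of simple curves.

Crossings along a strand are ordered first by the point $y$ at which they occur, and then by the rule at $y$. This description and the rule for parallel strands are $\mathcal G$-invariant, which gives the statement about order types.
\end{proof}

We now return to $S$. Let $\alpha_1,\alpha_2,\ldots$ be oriented curves representing all isotopy classes.

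\begin{proposition}
\label{prop:invariant}
There are order types $\tau_J$ of taut families in $S$, one for each finite $J\subset\A$, in which the curve with index $(j,n)$ is homotopic to $f^n\alpha_j$. They are compatible with restriction, and $f$ takes $\tau_J$ to $\tau_{\sigma J}$.
\end{proposition}

\begin{proof}
Fix $N$. Choose a core $F$ containing the curves $f^n\alpha_j$, for $(j,n)\in J_N$, as non-peripheral curves. Choose a core $F'$ containing $F\cup f(F)$ in its interior. Glue a \emph{connected} surface of genus two to all the boundary components of $F'$, to obtain a closed oriented surface $\Sigma$. The complements of $F$ and $f(F)$ in $\Sigma$ are connected, and have the same Euler characteristic and number of boundary components. Hence $f|_F$ extends to a homeomorphism $\psi$ of $\Sigma$.

Apply Proposition~\ref{prop:closed}, and move the resulting family into $F$ by Lemma~\ref{lem:order}(3). The surface $F'$ is incompressible in both $\Sigma$ and $S$. For the family and its image, lines which cross or have the same endpoints lie in one component of the preimage of $F'$. Hence homotopy, tautness and order type have the same meaning in $\Sigma$ and in $S$. This gives order types with the required properties for the subsets of $J_N$. By Lemma~\ref{lem:order}(1) and a diagonal argument, there is a sequence $N\to\infty$ along which the order type on each finite $J$ is eventually constant.
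\end{proof}

\subsection{Collapsing}

To realise these order types by a homeomorphism we use four known results.
\begin{enumerate}
\item[(K1)] The quotient of a closed surface by an upper semicontinuous decomposition into cell-like continua is homeomorphic to the surface, and the quotient map is a uniform limit of homeomorphisms (Moore's theorem; see \cite[Section 25]{Daverman}).
\item[(K2)] A homeomorphism between compact totally disconnected subsets of the interior of a disc extends to a homeomorphism of the disc fixing the boundary (see \cite[Chapter 13]{Moise}).
\item[(K3)] A bijection between the isotopy classes of curves of two orientable infinite-type surfaces, which preserves disjointness in both directions, is induced by a homeomorphism \cite{BDR}.
\item[(K4)] An orientation-preserving homeomorphism of such a surface which fixes the class of every curve is isotopic to the identity \cite{HMV}.
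\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:taut}]
A \emph{band} around an oriented curve $c_a$ is a neighbourhood $S^1\times[0,1]\subset S$ with $c_a=S^1\times\{1/2\}$, where the second coordinate increases towards the left. Let $u_a:M\to\R/\Z$ be this coordinate on the band, and $0$ elsewhere. We require that no three bands meet, and that two bands meet in one square around each crossing, with coordinates $(u_a,u_b)$. Any taut family has such bands, and they are unique up to ambient isotopy. By Lemma~\ref{lem:order}(2), we can therefore choose inductively curves $c_a$ and bands for all $a\in\A$, so that each finite subfamily has order type $\tau_J$.

\emph{The quotient surface.}
For a filling set $J$, let $Y_J$ be the quotient of $M$ by the components of the level sets of $(u_a)_{a\in J}$. These components are closed discs, one in each face, arcs running along bands, and points inside squares. Thus $Y_J$ is the square complex dual to the family. Let $q:M\to Y$ be the quotient by the components of the level sets of $(u_a)_{a\in\A}$. This decomposition is upper semicontinuous, and $Y$ is the inverse limit of the $Y_J$. Each fibre is a nested intersection of discs, arcs and points, so it is cell-like. By (K1), $Y$ is a surface.

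Each $c_a$ is a union of fibres, and $q$ is injective near each crossing. Hence the $q(c_a)$ are simple closed curves with the same crossings and corresponding faces. They are disjoint from $q(X)$. Since $X$ is infinite, any two of its points are separated by a curve, so $q$ is injective on $X$. Put $S'=Y\setminus q(X)$.

\emph{The map.}
By Proposition~\ref{prop:invariant} and Lemma~\ref{lem:order}(2), for each filling $J$ there exists $f_J\in[f;X]$ with $u_{\sigma a}\circ f_J=u_a$ for $a\in J$. It induces a homeomorphism $Y_J\to Y_{\sigma J}$, which does not depend on the choice. Indeed, two choices differ by a homeomorphism which preserves each $u_a$ and has a lift fixing $\partial\HH$. This lift preserves every line, and hence fixes every crossing, so the homeomorphism acts trivially on $Y_J$.

The induced maps are therefore compatible, and give a homeomorphism $\bar g$ of $Y$ with $u_{\sigma a}\circ\bar g=u_a$ for all $a$. It preserves orientation, as we see on any square.

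\emph{Identification of $S'$ with $S$.}
We claim that, given finitely many simple closed curves $c$ in $q^{-1}(S')$, there is a homeomorphism $\Phi':M\to Y$, equal to $q$ on $X$, such that each $\Phi'\circ c$ is homotopic to $q\circ c$ in $S'$. Cover $q(X)$ by the interiors of finitely many disjoint closed discs which miss the sets $q(c)$. A homeomorphism close enough to $q$ sends each $x\in X$ into the same disc as $q$ does, and sends each $c$ to a curve homotopic to $q\circ c$ outside the discs. Correcting it inside the discs by (K2) proves the claim.

It follows that $[c_a]\mapsto[q(c_a)]$ is a well-defined injection from the curves of $S$ to those of $S'$, which preserves intersection numbers. It is also onto. Given a curve $c'$ of $S'$, its preimage $c$ under a homeomorphism close to $q$ lies in $q^{-1}(S')$, and $q\circ c$ is homotopic to $c'$. By the claim $c$ is essential in $S$, so it is isotopic to some $c_a$. Applying the claim to $c$ and $c_a$ shows that $q(c_a)$ is isotopic to $c'$.

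By (K3) this bijection is induced by a homeomorphism $\Phi:S\to S'$, which extends over the ends to a homeomorphism $M\to Y$. Let $g=\Phi^{-1}\bar g\Phi$. Then $g$ and $f$ act in the same way on classes of curves, so $g\in[f;X]$ by (K4). The curves $\Phi^{-1}q(c_a)$ satisfy (1). They have the same classes and numbers of crossings as the $c_a$, so they satisfy (2).

\emph{Invariant measures.}
The map $\bar g$ takes the set $\{u_a\neq0\}$ to $\{u_{\sigma a}\neq0\}$, and no point lies in three such sets. For an invariant probability measure, the sets $\{u_{\sigma^na}\neq0\}$ therefore have equal measures with sum at most $2$, so they are null. Let $Z$ be the image under $\Phi^{-1}$ of the subset of $Y$ where every $u_a$ vanishes. Two points of this subset have different images in some $Y_J$, and so lie in different faces. This proves (3).
\end{proof}

\section{Entropy-Minimising Homeomorphisms}
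\label{sec:entropy}

In this section $g$ is a taut representative, with curves $c_a$. We show that any entropy it has away from $X$ is accounted for by ideal horseshoes. The facts from entropy theory which we use can be found in \cite{Downarowicz}.

\begin{theorem}[Entropy of taut representatives]
\label{thm:katok}
If $[f;X]$ has exponential type and $\mu$ is an ergodic measure for $g$ with $\mu(S)=1$, then $h_\mu(g)\leq\hniel[f;X]$.
\end{theorem}

Let $\mathcal P_J$ be the partition into the faces of $(c_a)_{a\in J}$. By Theorem~\ref{thm:taut}(3), every invariant probability measure satisfies
\begin{equation}
\label{eq:generate}
 h_\mu(g)=\sup_J h_\mu(g,\mathcal P_J).
\end{equation}
Write $C=\bigcup_{a\in J}c_a$ and $C^t=g^{-t}C$. A taut family with $v$ crossings and $k$ curves has at most $4v+2k$ faces. Since the curves are in minimal position, the number $N_n$ of faces of $C^0\cup\cdots\cup C^n$ satisfies
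\begin{equation}
\label{eq:faces}
 \limsup_{n\to\infty}\frac1n\log N_n\leq\max_{a,b\in J}\rho(c_a,c_b).
\end{equation}

\subsection{Stable and unstable sets}

Assume the hypotheses of Theorem~\ref{thm:katok}, and fix $h$ with $0<h<h_\mu(g)$. By Theorem~\ref{thm:taut}(3) and compactness of $X$, each point of $Z\setminus X$ lies in a face disjoint from $X$, for all large $J$. We can therefore fix a filling $J$ with $h_\mu(g,\mathcal P_J)>h$, and a face $P$ with $\mu(P)>0$ and $P\cap X=\varnothing$. We identify the disc $P$ with one of its lifts, which has compact closure in $\HH$.

From now on a \emph{line} is a lift of a curve of some $C^t$, and we say that it has \emph{time} $t$. A line has only finitely many times. It is a \emph{future line} if it has a time $t\geq0$, and a \emph{past line} if it has a time $t\leq0$. A lift of $g^n$ takes lines of time $t$ to lines of time $t-n$. We consider only points of $P$ which lie on no line and return to $P$ infinitely often in both directions of time.

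Let $T$ be the first return map to $P$, with return time $r$ and normalised measure $\nu$. Let $\xi(x)$ be the face of $C^0\cup\cdots\cup C^{r(x)}$ containing $x$. The function $r$ is constant on this face, so $\xi$ is a countable partition of $P$. By (\ref{eq:faces}), $\log N_n\leq Kn$ for some constant $K$ and all $n\geq1$. Since $r$ is integrable,
\[ H_\nu(\xi)\leq H_\nu(r)+K\int r\,d\nu<\infty . \]
This is the only use of exponential type. The $\xi$-itinerary of a point under $T$ determines its $\mathcal P_J$-itinerary under $g$, so $h_\nu(T,\xi)>0$ by Abramov's formula.

Put $\xi^+=\bigvee_{k\geq0}T^{-k}\xi$ and $\xi^-=\bigvee_{k\geq1}T^k\xi$. By Lemma~\ref{lem:convex}, $y\in\xi(x)$ exactly when no line with a time in $[0,r(x)]$ separates $x$ from $y$. On $\xi(x)$ the map $T$ is given by a single lift of $g^{r(x)}$. By induction, $y\in\xi^+(x)$ exactly when no future line separates $x$ from $y$. Likewise $y\in\xi^-(x)$ exactly when no past line does.

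Let $\nu^\pm_x$ be the conditional measures on $\xi^\pm(x)$. Since $H_\nu(\xi)$ is finite, the ergodic theorem for the conditional information function gives
\[ -\frac1k\log\nu_x^+\Bigl(\bigl(\textstyle\bigvee_{i=1}^kT^i\xi\bigr)(x)\Bigr)\longrightarrow h_\nu(T,\xi)>0 \]
almost everywhere. Hence almost every $\nu^+_x$ gives measure zero to each element of $\xi^-$. The same holds with the signs exchanged. In particular, all elements of $\xi^\pm$ are $\nu$-null.

\begin{definition}[Stable and unstable sets]
The \emph{stable set} $W^S(x)$ is the intersection, over all future lines, of the closed sides containing $x$. The \emph{unstable set} $W^U(x)$ is defined in the same way using past lines. Both are compact subsets of $\overline P$.
\end{definition}

A crossing point lies on only two lines, so it belongs to at most four stable sets and four unstable sets. There are countably many crossing points. After discarding a null set, we may thus assume that \emph{no stable or unstable set contains a crossing point}.

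Suppose $W^S(x)$ meets a line $\ell$ which is not a future line. It does so in an interval, which lies strictly on the same side as $x$ of every future line. If $W^S(y)$ also meets $\ell$, then the future lines separating $x$ from $y$ are exactly those which cross $\ell$ between the two intervals. In particular, the different stable sets meeting $\ell$ are linearly ordered along $\ell$.

\begin{lemma}
\label{lem:sets}
The following hold for almost every $x$, as do the statements with time reversed.
\begin{enumerate}
\item If a line $\ell$ separates $x$ from a point $y\in\xi^+(x)$, then $W^S(x)$ meets $\ell$ at a point which lies on the same side as $x$ of every line not separating $x$ from $y$. Such $\ell$ and $y$ exist.
\item Let $e$ and $e'$ be lines, or half-lines starting at crossing points, with $e$ not contained in a future line. If $W^S(x)$ meets both, then there are $y,y'\in\xi^-(x)$ whose stable sets meet both, and meet $e$ on opposite sides of $W^S(x)$.
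\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{lem:convex} to $C^{-k}\cup\cdots\cup C^k$. This gives a path in $P$ from $x$ to $y$, which meets $\ell$ at a point $z_k$. Any limit point of the $z_k$ lies in $W^S(x)$, is not a crossing point, and has the required property. Such $\ell$ and $y$ exist because $\nu_x^+(\xi^-(x))=0$.

(2) There are countably many pairs $e,e'$, so we may fix one. Let $E$ be the set of points whose stable sets meet both, and for $y\in E$ let $p(y)$ be the first point of $W^S(y)$ on $e$. Each level set of $p$ lies in one element of $\xi^+$. Hence the distribution of $p$ under $\nu_x^-|_E$ has no atoms. So almost every value of $p$ has both smaller and larger values within the same element of $\xi^-$.
\end{proof}

We say that the left, top, right and bottom sides of a rectangle lie on $\ell_1,\ell_2,\ell_3,\ell_4$ respectively.

\begin{lemma}
\label{lem:rectangle}
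There are a rectangle $R$ and a set $A\subset P\cap R$ of positive measure such that, for every $x\in A$, the set $W^S(x)$ meets the top and bottom of $R$, and $W^U(x)$ meets its left and right sides. The lines $\ell_2,\ell_4$ are not future lines, and $\ell_1,\ell_3$ are not past lines.
\end{lemma}

\begin{proof}
There are countably many rectangles, so it is enough to find one for almost every $x$. By Lemma~\ref{lem:sets}(1), $W^S(x)$ meets a line $\ell$ which is not a future line. By (2), there are $y_1,y_3\in\xi^-(x)$ whose stable sets meet $\ell$ on opposite sides of $W^S(x)$. For $j=1,3$ choose a future line $\ell_j$ separating $x$ from $y_j$. It is not a past line. By the order along $\ell$, it does not separate $x$ from the other point.

Let $e_1$ be the part of $\ell_1$ on the same side of $\ell_3$ as $x$, and define $e_3$ symmetrically. By the reversed form of (1), $W^U(x)$ meets $e_1$ and $e_3$. By the reversed form of (2), there are $y_2,y_4\in\xi^+(x)$ whose unstable sets meet $e_1$ and $e_3$, and meet $e_1$ on opposite sides of $W^U(x)$. For $j=2,4$ choose a past line $\ell_j$ separating $x$ from $y_j$. It is not a future line, and again it does not separate $x$ from the other point.

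The line $\ell_2$ crosses each of $e_1$ and $e_3$ between $W^U(x)$ and $W^U(y_2)$. These crossings are therefore on the same side of $\ell_4$ as $x$. The same holds with $2$ and $4$ exchanged. So the four lines, with the sides containing $x$, bound a rectangle $R$. The points where $W^U(x)$ meets $e_1$ and $e_3$ lie in $R$. By (1), applied to $y_2$ and $y_4$, the set $W^S(x)$ meets $\ell_2$ and $\ell_4$ in $R$.
\end{proof}

\subsection{Markov lifts}

\begin{definition}[Markov lift]
A line is \emph{vertical} if it meets the top and bottom of $R$, and \emph{horizontal} if it meets the left and right sides. A lift $w$ of a positive power of $g$ is \emph{Markov} if $w^{-1}\ell_1$ and $w^{-1}\ell_3$ are vertical, and $w\ell_2$ and $w\ell_4$ are horizontal.
\end{definition}

If $w$ is Markov, the four points where $w^{-1}\ell_1$ and $w^{-1}\ell_3$ cross $\ell_2$ and $\ell_4$ lie in both $R$ and $w^{-1}R$. Hence $Q_w=R\cap w^{-1}R$ is the rectangle with these corners. It crosses $R$ from top to bottom, and $wQ_w$ crosses $R$ from left to right.

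\begin{lemma}
\label{lem:many}
For infinitely many $n$, the map $g^n$ has at least $e^{nh}$ Markov lifts.
\end{lemma}

\begin{proof}
We first shrink $A$. The position of $W^S(x)$ along the top of $R$ has no atoms, and there are countably many lines. So there are $z_1,z_3\in A$ and future lines $\lambda_1,\lambda_3$ such that, for a set of $x\in A$ of positive measure,
\[ W^S(z_1),\quad\lambda_1,\quad W^S(x),\quad\lambda_3,\quad W^S(z_3) \]
meet the top in this order from left to right. Replace $A$ by this set. Since $\lambda_j$ separates $z_j$ from $x$, it also crosses the bottom.

Let $R'$ be the part of $R$ between $\lambda_1$ and $\lambda_3$. Every future line $\lambda$ meeting $R'$ is vertical. For if $\lambda$ met the left side of $R$, it would run from there to $\lambda_1$ inside $R$. It would then separate the points where $W^S(z_1)$ meets the top and the bottom, which a future line cannot do. The right side is excluded in the same way. Shrink $A$ once more by the same construction with time reversed.

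Let $n$ be large compared with the times of all the lines named so far. For $x\in A\cap g^{-n}A$, let $w=w_x$ be the lift of $g^n$ with $w(x)\in A$. The set $w^{-1}W^U(wx)$ lies on the closed side containing $x$ of every line with a time at most $n$. It is therefore contained in $R'$. It meets the future lines $w^{-1}\ell_1$ and $w^{-1}\ell_3$, so these are vertical. By symmetry $w\ell_2$ and $w\ell_4$ are horizontal, and $w$ is Markov.

Suppose $w_x=w_y=w$, and that a line $\lambda$ with a time in $[0,n]$ separates $x$ from $y$. The set $W^S(x)$ meets the top and bottom of $Q_w$, and $w^{-1}W^U(wx)$ meets its other two sides. Both sets lie on the closed side of $\lambda$ containing $x$. The same is true for $y$. Hence $\lambda$ crosses all four sides of $Q_w$. This is impossible, because $\lambda$ meets $Q_w$ in an interval and misses its corners. Thus $w_x$ determines the $\mathcal P_J$-itinerary of $x$ up to time $n$.

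The measure of $A\cap g^{-n}A$ is bounded away from zero for infinitely many $n$. By the Shannon-McMillan-Breiman theorem, for large such $n$ this set contains points with at least $e^{nh}$ different itineraries.
\end{proof}

\subsection{From Markov lifts to ideal horseshoes}

Markov lifts need not be nested at infinity, since $w^{-1}\ell_1$ may cross $\ell_1$ outside $R$. We remedy this by passing to limits of lines.

\begin{lemma}
\label{lem:ideal}
There is a constant $\kappa$, depending only on $R$, with the following property. If $g^n$ has $m_0\geq5\kappa$ Markov lifts, then there is an ideal horseshoe of period $2n$ with at least $((m_0/\kappa)^2-12)/5$ branches.
\end{lemma}

\begin{proof}
Let $w$ be Markov. A vertical line $\lambda$ crosses $wQ_w$ from top to bottom, so $w^{-1}\lambda$ is vertical and meets $R$ inside $Q_w$. Similarly $w$ takes horizontal lines to horizontal lines. Hence products of Markov lifts are Markov, with $Q_{w'w}=Q_w\cap w^{-1}Q_{w'}$. Since $w$ preserves orientation, the map $Q_w\to wQ_w$ either preserves both the horizontal and vertical directions, or reverses both. In the first case we call $w$ \emph{direct}.

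Let $w,w'$ be Markov lifts of $g^n$. If $Q_w$ meets $Q_{w'}$, or $wQ_w$ meets $w'Q_{w'}$, then $w'w^{-1}$ or $w'^{-1}w$ is one of the finitely many deck transformations $\gamma$ with $\gamma R\cap R\neq\varnothing$. For a suitable $\kappa$ we can therefore select at least $m_0/\kappa$ lifts, all direct or all not, for which neither overlap occurs. Their products in pairs are direct lifts $w_1,\ldots,w_m$ of $g^{2n}$, with $m\geq(m_0/\kappa)^2$. The rectangles $Q_i=Q_{w_i}$ are disjoint, and we number them from left to right. The rectangles $w_iQ_i$ are also disjoint. The same disjointness holds for the words of each length, so these words are distinct.

Orient vertical lines upwards. Let $\mathcal I$ be the set of $i$ for which $w_iQ_i$ is neither highest nor lowest. We claim that, for $i\in\mathcal I$, the endpoints of $w_i^{-k}\ell_1$ converge to those of an oriented geodesic $\beta_i$ with $w_{i*}\beta_i=\beta_i$.

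The lines $v\ell_2$, for words $v$ of length $k$, are distinct lifts of one simple curve, so they are disjoint. Every vertical line $\lambda$ crosses all of them, in order of height. At least $m^{k-1}$ of them lie above $w_i^k\ell_2$, and at least $m^{k-1}$ lie below. Applying $w_i^{-k}$, we see that all the lines $w_i^{-k}\lambda$ cross the same $m^{k-1}$ disjoint deck translates of $\ell_2$ after crossing $\ell_2$. Only finitely many translates meet a compact set. Hence the upper endpoints of these lines lie in an arc whose diameter tends to $0$ as $k\to\infty$. The lines $w_i^{-k'}\ell_1$ with $k'\geq k$ are of this form, so their upper endpoints converge. The lower endpoints converge in the same way, to a point on the other side of $\ell_2$. This proves the claim.

For oriented geodesics, write $\beta\leq\beta'$ if the closed arc to the left of $\beta$ is contained in that to the left of $\beta'$, and $\beta<\beta'$ if it is contained in its interior. For $i<j$ and $p,q\in\mathcal I$, the lines $w_i^{-1}w_p^{-k}\ell_1$ and $w_j^{-1}w_q^{-k}\ell_1$ are disjoint lifts of one curve, passing through $Q_i$ and $Q_j$. In the limit,
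\begin{equation}
\label{eq:monotone}
 w_{i*}^{-1}\beta_p\leq w_{j*}^{-1}\beta_q .
\end{equation}
In particular $\beta_i\leq\beta_j$ for $i<j$ in $\mathcal I$.

These two geodesics have no common endpoint. Otherwise $w_i$ and $w_j$ would both fix that point. Its stabiliser in the deck group is a cyclic group $\langle\gamma\rangle$, which is normalised by $w_i$ and contains $w_jw_i^{-1}=\gamma^s$. Every word of length $k$ in $w_i,w_j$ would then equal $\gamma^tw_i^k$ with $|t|\leq k|s|$, whereas there are $2^k$ distinct words. Hence $\beta_i<\beta_j$.

Let $p$ and $q$ be the second and the second-last elements of $\mathcal I$. Let $H_1$ be the half-plane to the left of $\beta_p$, and $H_3$ the half-plane to the right of $\beta_q$. For $p<i<q$, (\ref{eq:monotone}) gives
\[ \beta_p<w_{p*}^{-1}\beta_q\leq w_{i*}^{-1}\beta_p<w_{i*}^{-1}\beta_q\leq w_{q*}^{-1}\beta_p<\beta_q . \]
So $w_{i*}$ maps each of $H_1$ and $H_3$ into its own interior. In the same way, $w_{i*}^{-1}V$ and $w_{j*}^{-1}V$ are disjoint if some index lies strictly between $i$ and $j$. At most six indices fail to satisfy $p<i<q$.

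Reversing time, and using the vertical order of the $w_iQ_i$, gives $H_2$ and $H_4$ at the cost of six more indices. Every horizontal line crosses every vertical line from left to right. In the limit, each geodesic bounding $H_2$ or $H_4$ has one endpoint in the closed left arc of every $\beta_i$, and the other in the closed right arc. Since $p$ and $q$ are not extreme in $\mathcal I$, it crosses $\beta_p$ and $\beta_q$. We therefore have a frame.

Each of the remaining indices has at most four neighbours in the two orders. So at least $(m-12)/5$ of them can be chosen with no two adjacent in either order. These give an ideal horseshoe.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:katok}]
Lemmas~\ref{lem:many} and~\ref{lem:ideal} give $\hniel[f;X]\geq h$ whenever $0<h<h_\mu(g)$.
\end{proof}

\subsection{The least entropy in a class}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
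Every member of the class agrees with $f$ on $X$, so has entropy at least $\htop(f|_X)$. Given an ideal horseshoe of period $n$ with $m\geq2$ branches, apply Theorem~\ref{thm:forcing} to the words of length $k$. This bounds the entropy below by $\frac1{nk}\log(m^k-4)$. Letting $k\to\infty$ proves (1).

Let $g$ be a taut representative. An ergodic measure for $g$ is carried either by $X$ or by $S$. Its entropy is at most $\htop(f|_X)$ in the first case. In the second case it is at most $\hniel[f;X]$ by Theorem~\ref{thm:katok}, if the class has exponential type. The variational principle gives (2). Statement (3) follows from (\ref{eq:generate}), (\ref{eq:faces}) and the variational principle.
\end{proof}

\begin{corollary}
Suppose $[f;X]$ has exponential type.
\begin{enumerate}
\item For $k\geq1$, the least entropy in $[f^k;X]$ is $k$ times the least entropy in $[f;X]$.
\item If $\htop(f|_X)=0$, and in particular if $X$ is countable, the least entropy is $\hniel[f;X]$. Either the class contains a homeomorphism of zero entropy, or it has an ideal horseshoe with two branches, and not both.
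\end{enumerate}
\end{corollary}

\begin{proof}
The class $[f^k;X]$ has exponential type, and passing to words of length $k$ shows that $\hniel[f^k;X]=k\,\hniel[f;X]$. A homeomorphism of a countable compact set has zero entropy, since its ergodic measures are periodic. Both statements now follow from Theorem~\ref{thm:main}.
\end{proof}

The second statement covers the finite collections of homoclinic and heteroclinic orbits studied in \cite{Collins02}. For these the class relative to the orbits always contains a homeomorphism of least entropy, even when the trellis mapping class contains no diffeomorphism of least entropy.

\appendix

\section{Isotopies of Taut Families}
\label{sec:appendix}

In this appendix we prove the two lemmas on taut families stated in Section~\ref{sec:classes}. The arguments are standard; for related results on cross-cuts see \cite[Appendix A]{Collins02}.

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
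Take a path in general position with the fewest crossings. Suppose it crosses a line $\ell$ twice. Replace the part between two successive crossings of $\ell$ by a path running alongside $\ell$. The new part crosses each other line at most once, and only if that line separates its ends, in which case the old part crossed it too. The number of crossings has decreased, a contradiction. So each line is crossed at most once, and is crossed exactly when it separates the two points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
(1) Up to deck transformations, there are finitely many pairs of lines which cross or have the same endpoints. A geodesic which crosses two given crossing geodesics passes within a bounded distance of their common point. So there are also finitely many pairwise crossing triples up to deck transformations. An order type is thus determined by finitely many binary choices.

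(2) The order type and the endpoints determine on which side of a line each disjoint line lies, and the order of all the crossings along each line. By induction we may assume that $c_b=c'_b$ for all $b\neq a$. Let $K$ be the union of these curves. By Lemma~\ref{lem:convex}, matched lifts of $c_a$ and $c'_a$ pass through the same sequence of complementary components of the preimage of $K$. Two such components share at most one edge, so the lifts also cross the same edges. The crossings on each edge occur in the same order for the two curves.

After an isotopy sliding along $K$, we may therefore assume that matched lifts meet the preimage of $K$ in the same points. The complementary components are simply connected. So in the surface cut along $K$, the curves $c_a$ and $c'_a$ become two systems of disjoint arcs which are homotopic relative to their ends, or two homotopic simple closed curves. These are ambient isotopic relative to the boundary \cite{Epstein}.

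(3) Isotope $\partial F$ so that it is in general position and has the fewest crossings with the family. If there is a crossing, then $\partial F$ bounds a bigon with some $c_a$. Take an innermost such bigon. Since the family is taut, every arc of another curve in the bigon joins its two sides. Pushing $\partial F$ across the bigon removes two crossings with $c_a$ and does not increase the number of other crossings, a contradiction. So the family misses $\partial F$. Its curves are homotopic to non-peripheral curves of $F$, so they lie in $F$.
\end{proof}

\end{document}
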